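\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\mr}{\operatorname{mr}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\wD}{\widetilde D}

\begin{document}

\title{Meridional rank and the twisting of closed braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the meridional rank of a closed braid from below in terms of its fractional Dehn twist coefficient $\omega$. For an $n$-braid with $|\omega|>k-2$, where $3\le k\le n$, the meridional rank is at least $k$, and this threshold is optimal for all $k$ and $n$. In particular, meridional rank, bridge number and braid index all equal $n$ when $|\omega|>n-2$. It follows that the Cappell--Shaneson conjecture holds for a random closed braid, and we obtain the best constant in a theorem of Feller and Hubbard. We also show that Cornwell's lower bound, the degree of an irreducible KCH representation, is sharp on all but finitely many knots in every family obtained by adding full twists to a braid.
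\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a link in $S^3$, and write $\pi_L$ for the fundamental group of its complement. The \emph{meridional rank} $\mr(L)$ is the least number of meridians that generate $\pi_L$. It is at most the bridge number $b(L)$, which is at most the braid index. Cappell and Shaneson asked whether $\mr(L)=b(L)$ always holds \cite[Problem 1.11]{Kir}. The difficulty is to bound $\mr(L)$ from below.

One lower bound comes from knot contact homology. A \emph{KCH representation} of a knot group is a homomorphism to $\GL_n\C$ that sends a meridian to a diagonalizable matrix having $1$ as an eigenvalue of multiplicity $n-1$. Cornwell proved that $n\le\mr(K)$ when the representation is irreducible, and that this is sharp for torus knots and for the $(-2,3,2k+1)$ pretzel knots \cite{C1}. The bound is also sharp for certain iterated cables \cite{CH} and for iterated Whitehead doubles of 2-bridge knots \cite{GGLW}, but not for all knots \cite{C2}. Other methods give $\mr=b$ for Montesinos links \cite{BZ}, torus links \cite{RZ}, knots whose exterior is a graph manifold \cite{BDJW}, and several families with Coxeter quotients \cite{BBK}. A recent account is in the introduction of \cite{GGLW}.

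These results concern links of a special form. Here we consider the closure $\widehat\beta$ of an arbitrary braid $\beta\in B_n$, and assume only that its fractional Dehn twist coefficient $\omega(\beta)$ is large enough. The normalization is $\omega(\Delta^2\beta)=\omega(\beta)+1$, where $\Delta^2$ is the full twist. Throughout, $n\ge3$.

\subsection{Results}
Our main result is the following lower bound.

\begin{thm}\label{ThmMain}
Let $\beta\in B_n$ and let $k$ be an integer with $3\le k\le n$. If $|\omega(\beta)|>k-2$, then $\mr(\widehat\beta)\ge k$. In particular, if $|\omega(\beta)|>n-2$, then the meridional rank, bridge number and braid index of $\widehat\beta$ all equal $n$.
\end{thm}

The hypothesis cannot be weakened: for all $3\le k\le n$ there is an $n$-braid with $\omega=k-2$ whose closure has meridional rank less than $k$ (Section \ref{SecSharp}).

The closest earlier result concerns the braid index. Using the Upsilon invariant, Feller and Hubbard proved that $\widehat\beta$ has braid index $n$ when $|\omega(\beta)|>n-1$ \cite[Theorem 1.1]{FH}. They noted that examples of Malyutin and Netsvetaev \cite{MN} rule out any constant below $n-2$, and left open whether $n-2$ suffices. Theorem \ref{ThmMain} shows that it does, even for the meridional rank.

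\begin{cor}\label{CorGeneric}
\begin{enumerate}
\item For every $\gamma\in B_n$, the closure of $\Delta^{2j}\gamma$ has $\mr=b=n$ for all but at most $2n-3$ integers $j$.
\item Let $\beta_\ell$ be the position after $\ell$ steps of the simple random walk on $B_n$, for a finite symmetric generating set. The probability that $\mr(\widehat{\beta_\ell})=b(\widehat{\beta_\ell})=n$ tends to $1$ as $\ell\to\infty$.
\end{enumerate}
\end{cor}

Part (1) is immediate. Part (2) follows from a theorem of Malyutin, which says that for each constant $C$ the probability that $|\omega(\beta_\ell)|\le C$ tends to $0$; see \cite{Ito}.

Behind Theorem \ref{ThmMain} is a description of the subgroups generated by few meridians.

\begin{thm}\label{ThmFree}
Let $\beta\in B_n$, let $r\ge3$, and suppose $|\omega(\beta)|>r-1$. A subgroup of $\pi_{\widehat\beta}$ generated by $r$ meridians is either free and of infinite index, or it is the whole group and $r\ge n$.
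\end{thm}

For pseudo-Anosov braids less twisting may be enough.

\begin{thm}\label{ThmProngs}
Let $\beta\in B_n$ be pseudo-Anosov, with $p$ prongs on the boundary of the disk, and suppose that the integer $q=p|\omega(\beta)|$ is at least $3$. Then the conclusion of Theorem \ref{ThmFree} holds for every $r\le q$. In particular $\mr(\widehat\beta)\ge\min(n,q+1)$.
\end{thm}

Finally, we show that the irreducible KCH representations of top degree, which Cornwell found for torus knots, occur in every twist family.

\begin{thm}\label{ThmKCH}
Suppose that $\gamma\in B_n$ closes to a knot. For all but finitely many integers $j$, the group of the closure of $\Delta^{2j}\gamma$ has an irreducible KCH representation of degree $n$.
\end{thm}

Thus Cornwell's bound is eventually sharp in each family. The proof of Theorem \ref{ThmKCH} is perturbative and gives no control on the exceptional $j$. To reach the uniform and optimal threshold of Theorem \ref{ThmMain}, we replace the linear representation by an action on a tree-like set.

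In Section \ref{SecRays} we construct this action from the Nielsen--Thurston decomposition of the braid. Section \ref{SecKCH} contains the proof of Theorem \ref{ThmKCH}, and is independent of Section \ref{SecRays}. Theorems \ref{ThmMain}, \ref{ThmFree} and \ref{ThmProngs} are proved in Section \ref{SecRank}. Section \ref{SecSharp} gives the extremal examples and says what remains open.

\section{Closed braids and ray systems}\label{SecRays}

\subsection{The group of a closed braid}
Let $D_n$ be a closed disk $D$ with $n$ small open disks removed, carrying a hyperbolic metric with geodesic boundary. Put $F=\pi_1(D_n)$, and let $\wD\subset\mathbb H^2$ be the universal cover. Denote by $\cA$ the set of boundary lines of $\wD$ that lie over $\partial D$, and by $\cP$ the set of the other boundary lines. Put $\Omega=\cA\cup\cP$. A \emph{meridian} in $F$ is a generator of $\Stab_F(x)$ for some $x\in\cP$.

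Represent $\beta$ by a homeomorphism of $D_n$ that is the identity on $\partial D$, and let $L=\widehat\beta$. The mapping torus is the exterior of the union of $L$ and the braid axis. Its group $G=F\rtimes\Z$ acts on $\wD$ by lifts of powers of $\beta$. This action permutes $\cA$ and $\cP$, and it extends to the limit set of $F$, preserving the cyclic order.

For $v\in\cA$, let $t_v\in G$ be the lift of $\beta$ that fixes $v$ pointwise. Then $ht_vh^{-1}=t_{hv}$ for $h\in G$. The $t_v$ are meridians of the axis, so
\[\pi_L=G/N,\qquad N=\langle t_v\mid v\in\cA\rangle .\]
The map $F\to\pi_L$ is onto, and every meridian of $L$ is the image of a meridian in $F$.

The points of the limit set other than the endpoints of $v$ are linearly ordered, and both $t_v$ and $\Stab_F(v)\cong\Z$ preserve this order. The coefficient $\omega=\omega(\beta)$ is the translation number of $t_v$, measured in units of the translation by a generator of $\Stab_F(v)$ \cite{Mal,IK}.

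\subsection{Ray systems}
\begin{defn}
A \emph{ray system} for $\beta$ consists of $p\ge1$ pairwise disjoint, embedded, infinite geodesic rays in $D_n$ that leave $\partial D$ orthogonally. We require that, for $v\in\cA$, the set of ideal endpoints of the lifted rays that start on $v$ is invariant under $t_v$.
\end{defn}

The rays that start on $v$ cut $\wD$ into convex \emph{sectors}. We number these consecutively by $\Z$, following the boundary orientation of $v$. Each $x\in\Omega\setminus\{v\}$ lies in one sector, whose number we call $s_v(x)$. Set
\[\angle_v(x,y)=s_v(y)-s_v(x),\qquad s_v(X)=\{s_v(x)\mid x\in X\setminus\{v\}\}\quad(X\subset\Omega).\]
A generator of $\Stab_F(v)$ shifts the endpoints by $p$ places, so $t_v$ shifts them by
\[q=p|\omega|\]
places. If necessary we replace all the $t_v$ by their inverses, so that the shift is positive.

\begin{lem}\label{LemAxioms}
A ray system has the following properties.
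\begin{enumerate}
\item[(S1)] $\angle_{hv}(hx,hy)=\angle_v(x,y)$ for $h\in G$, and $\angle_v(x,t_vx)=q$.
\item[(S2)] Let $u,v\in\cA$ be distinct. Every sector at $v$ that does not contain $u$ lies in the sector at $u$ that contains $v$. In particular, $s_v(x)\ne s_v(u)$ implies $s_u(x)=s_u(v)$.
\item[(S3)] For $x,y\in\Omega$, only finitely many $v\in\cA\setminus\{x,y\}$ have $|\angle_v(x,y)|\ge2$.
\end{enumerate}
\end{lem}

\begin{proof}
The functions $\angle_v$ are determined by the cyclic order at infinity, which gives (S1).

Let $Y_v$ be the union of $v$ and the rays that start on it. The sets $Y_u$ and $Y_v$ are connected and disjoint, so $Y_u$ lies in one sector at $v$. If $Q$ is any other sector at $v$, then $Q\cup Y_v$ is connected and misses $Y_u$. This gives (S2).

For (S3), join $x$ to $y$ by a compact geodesic segment. If $|\angle_v(x,y)|\ge2$, the segment crosses two consecutive rays at $v$. Its orthogonal projection to $v$ then has length bounded below independently of $v$, so $v$ lies within a bounded distance of the segment. Only finitely many boundary lines do so.
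\end{proof}

We now fix a ray system for each braid. Cut $D_n$ along the canonical reduction system of $\beta$, and let $\Sigma$ be the piece containing $\partial D$. The components of $D\setminus\Sigma$ are disks, which we call \emph{holes}. There are at least two of them. The \emph{weight} of a hole is the number of the $n$ removed disks that it contains. On $\Sigma$ the braid is either pseudo-Anosov or periodic.

\smallskip
\noindent\emph{Case} (A)\emph{: $\beta$ is pseudo-Anosov on $\Sigma$.} The complementary region of the stable lamination that contains $\partial D$ is a crown, with one spike for each boundary prong; see \cite{CB}. Take the $p$ orthogonal rays from $\partial D$ that run out these spikes.

\smallskip
\noindent\emph{Case} (B)\emph{: $\beta$ is periodic on $\Sigma$, of order $m$.} Then $\beta$ is freely isotopic on $\Sigma$ to a map conjugate to a rotation, and $m\omega\in\Z$. If $m\ge2$, at most one hole is invariant, and we call it \emph{central}. The other holes lie in orbits of size $m$. Choose a rotation-invariant system of disjoint arcs in $\Sigma$, running from $\partial D$ to the holes, as follows.
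\begin{enumerate}
\item[(B1)] If $m=1$, take one arc to each hole. Here $p\ge2$ and $\omega\in\Z$.
\item[(B2)] If $m\ge2$ and there are at least three non-central holes, take one arc to each of them. Here $p\ge3$.
\item[(B3)] If $m=2$ and there are just two holes, take one arc to each. Here $p=2$, and both holes have weight $n/2\ge2$.
\item[(B4)] If $m=2$ and there are just three holes, take one arc to each non-central hole and two arcs to the central hole. Here $p=4$ and $2\omega\in\Z$.
\end{enumerate}
These cases are exhaustive. The arcs are obtained by lifting disjoint arcs from the quotient of $\Sigma$ by the rotation, and no two are isotopic. Spin the end of each arc infinitely often around its hole, in the positive direction, and straighten the result. This gives a ray system whose rays spiral onto boundaries of holes.

\section{KCH representations in twist families}\label{SecKCH}

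Let $x_1,\dots,x_n$ be the standard generators of $F$ and put $c=x_1\cdots x_n$. A braid acts on $F$ by an automorphism that fixes $c$, and $\Delta^2$ acts as conjugation by $c$. A representation of $F$ descends to the group of the closed braid exactly when it is unchanged by this automorphism.

\medskip
\noindent{\bf Theorem \ref{ThmKCH}.} {\it Suppose that $\gamma\in B_n$ closes to a knot. For all but finitely many integers $j$, the group of the closure of $\Delta^{2j}\gamma$ has an irreducible KCH representation of degree $n$.}

\begin{proof}
Let $e_1,\dots,e_n$ be the standard basis of $\C^n$, and let $E_{ii}$ be the diagonal matrix units. For a matrix $M$ near $2\Id$, define $\rho_M:F\to\GL_n\C$ by
\[\rho_M(x_i)=\Id-E_{ii}M.\]
This matrix fixes a hyperplane and multiplies $e_i$ by $1-M_{ii}\ne1$. Put $g(M)=\rho_M(c)$. Then $g(2\Id)=-\Id$, and the derivative of $g$ at $2\Id$ multiplies each matrix entry by $\pm1$. So $g$ maps a neighborhood of $2\Id$ biholomorphically onto a neighborhood of $-\Id$.

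Write $\gamma(x_i)=u_ix_{\tau(i)}u_i^{-1}$, where $\tau$ is a permutation. Let $T(M)$ be the matrix whose $i$th column is $\rho_M(u_i)e_{\tau(i)}$. Then $T_0=T(2\Id)$ is a signed permutation matrix. Choose $Y_0$ with $\exp Y_0=T_0^{-1}$, such that the imaginary parts of its eigenvalues lie in $(-\pi,\pi]$. No two eigenvalues of $Y_0$ differ by a non-zero multiple of $2\pi\sqrt{-1}$, so $\exp$ is a local biholomorphism at $Y_0$.

Put $M(Y,\varepsilon)=g^{-1}(-\exp\varepsilon Y)$. By the implicit function theorem, the equation
\[\exp(Y)\,T(M(Y,\varepsilon))=\Id\]
has a solution $Y(\varepsilon)$ for small $\varepsilon$, with $Y(\varepsilon)\to Y_0$ as $\varepsilon\to0$. Take $\varepsilon=1/j$ with $|j|$ large, and let $M=M(Y(\varepsilon),\varepsilon)$. Then $g(M)^jT(M)=(-1)^j\Id$.

Let $\rho'$ be the composition of $\rho_M$ with the automorphism $\Delta^{2j}\gamma$. The image of $\Id-\rho'(x_i)$ is spanned by $g(M)^j\rho_M(u_i)e_{\tau(i)}=\pm e_i$. Hence $\rho'(x_i)=\Id-E_{ii}M'$ for some matrix $M'$. As $|j|\to\infty$ we have
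\[\rho'(x_i)\longrightarrow T_0^{-1}(\Id-2E_{\tau(i)\tau(i)})T_0=\Id-2E_{ii},\]
so $M'\to2\Id$. Also $g(M')=\rho'(c)=g(M)$. Therefore $M'=M$ for large $|j|$, and $\rho_M$ descends to a KCH representation of the knot group.

Let $U\ne0$ be an invariant subspace. As $M$ is invertible, some $\rho_M(x_i)$ acts non-trivially on $U$. The $x_i$ are conjugate in the knot group, so all of them act non-trivially on $U$. Thus $U$ contains every $e_i$.
\end{proof}

\section{Meridional subgroups and rank bounds}\label{SecRank}

Call $H\le F$ an \emph{$r$-subgroup} if it is non-trivial and generated by at most $r$ meridians. Put
\[P(H)=\{x\in\cP\mid \Stab_F(x)\le H\}.\]
In Cornwell's argument, $r$ meridians span an invariant subspace of dimension at most $r$. The counterpart here is that $P(H)$ meets few sectors at each $v$.

\subsection{Counting sectors}
Let $H$ be an $r$-subgroup and put $S=H\backslash\wD$. Each generator determines a boundary circle of $S$ that maps with degree one to $\partial D_n$. Cap these circles with disks, and call the resulting surface $\overline S$. It is simply connected.

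\begin{lem}\label{LemCover}
If $H\ne F$, then $\overline S$ has no compact boundary component. Hence $H$ acts freely on $\cA$, and $P(H)$ is the union of the $H$-orbits of the lines fixed by the generators.
\end{lem}

\begin{proof}
If $\overline S$ has a compact boundary component, then it is a disk. Its boundary must be the whole preimage of $\partial D$, so all other boundary circles of $S$ are capped. Then $\overline S\to D$ is a covering map. It has degree one, and so $H=F$.
\end{proof}

\begin{lem}\label{LemCount}
Let $H\ne F$ be an $r$-subgroup and let $v\in\cA$. Then $s_v(P(H))$ has at most $r$ elements in case \textup{(A)}, at most $2r$ in cases \textup{(B1)} and \textup{(B2)}, at most $3r/2$ in case \textup{(B3)}, and at most $3r$ in case \textup{(B4)}.
\end{lem}

\begin{proof}
As $H$ acts freely on $\cA$, the set $Y_v$ projects injectively to $S$. Call a ray at $v$ \emph{trapped} if its endpoint is in the limit set of $H$, and \emph{free} otherwise. Let $a$ be the number of trapped rays. We bound $a$ below, and first show that $|s_v(P(H))|\le r+a$ when $a$ is finite.

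A free ray projects to a properly embedded ray in $\overline S$, which separates $\overline S$. Two consecutive free rays therefore bound a region of $\overline S$, and the regions for different consecutive pairs are disjoint. At most $r$ of these regions contain a cap. A region without a cap is a simply connected subsurface of $S$. It lifts homeomorphically onto the part of $\wD$ between the two rays, so that part contains no line of $P(H)$. A part with $a'$ trapped rays inside it consists of $a'+1$ sectors. This gives the bound $r+a$.

In case (A) we claim that $a=0$; compare \cite{SS}. Let $S_0$ be the compact convex core of $S$. By the theorem of M.~Hall, in the geometric form of \cite{Sc}, $S_0$ embeds in a finite cover $D'$ of $D_n$ that is covered by $S$. A trapped ray is asymptotic both to $S_0$ and to a half-leaf of the lifted stable lamination. In $D'$ this half-leaf lies in a component $\Sigma'$ of the preimage of $\Sigma$. The lamination $\Lambda'$ in $\Sigma'$ is the stable lamination of a pseudo-Anosov map. So it fills $\Sigma'$, and the half-leaf accumulates on all of it. Hence $\Lambda'\subset S_0$. The closed geodesics that bound $S_0$ do not cross $\Lambda'$, so $\Sigma'\subset S_0$. Then $S$ contains a closed lift of $\partial D$, contrary to Lemma \ref{LemCover}.

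In case (B), the endpoint of each ray is fixed by an element of $F$ that represents the boundary of a hole. Since $H$ is finitely generated, the ray is trapped only if it spirals in $S$ onto a closed lift of that boundary. Such a lift bounds a disk $E$ in $\overline S$. The disk contains no component of the preimage of $\Sigma$, as there is no closed lift of $\partial D$. So $E$ covers the hole, necessarily with degree one.

It follows that the number of caps in $E$ is the weight of the hole, and that as many rays spiral onto $\partial E$ as spiral onto the hole. Different closed lifts bound disjoint disks. Hence, if every hole of weight $w$ receives at most $\kappa w$ rays, then $a\le\kappa r$. We may take $\kappa=1,1,\frac12,2$ in the four cases.
\end{proof}

\begin{cor}\label{CorCount}
Suppose $r\ge2$ and $|\omega|>r-1$. Then $|s_v(P(H))|\le q$ for every $r$-subgroup $H\ne F$ and every $v\in\cA$. Moreover $q\ge3$, except in case \textup{(A)} with $p=1$, $|\omega|=2$ and $r=2$.
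\end{cor}

\begin{proof}
Recall that $q=p|\omega|$ is an integer. In case (A) we have $q\ge r$ and $q>p$, so $q=2$ occurs only in the stated exception. In cases (B1)--(B4) we have, respectively,
\[q\ge2r,\qquad q\ge3r-2\ge2r,\qquad q\ge2r-1\ge 3r/2,\qquad q\ge4r-2\ge3r.\qedhere\]
\end{proof}

\subsection{The rank bounds}
We need two more lemmas, which are proved after the theorems. The first says that a subgroup meeting few sectors can be replaced by one whose sectors are pairwise inequivalent under $t_v$. It is a folding argument in the spirit of Stallings \cite{St}.

\begin{lem}\label{LemFold}
Suppose that $q\ge3$, and that $|s_v(P(H))|\le q$ for all $r$-subgroups $H\ne F$ and all $v\in\cA$. Then each $r$-subgroup has the same image in $\pi_L$ as an $r$-subgroup $H$ such that either $H=F$, or $s_v(P(H))$ injects into $\Z/q\Z$ for every $v\in\cA$.
\end{lem}

The second is a Greendlinger-type lemma for $N$. Its proof is modelled on the theory of rotating and spinning families \cite{DGO,CMM}, with (S2) in the role of the Behrstock inequality. That theory requires large rotation angles, whereas we need the value $q=3$.

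\begin{lem}\label{LemGreen}
Suppose that $q\ge3$. Let $x\in\cP$ and $\nu\in N\setminus\{1\}$. Then $\angle_v(x,\nu x)$ is a non-zero multiple of $q$ for some $v\in\cA$.
\end{lem}

\begin{prop}\label{PropFree}
Under the hypotheses of Lemma \ref{LemFold}, a subgroup of $\pi_L$ generated by $r$ meridians is either free and of infinite index, or it is $\pi_L$ and $r\ge n$.
\end{prop}

\begin{proof}
The subgroup is the image of an $r$-subgroup $H$ as in Lemma \ref{LemFold}. If $H=F$, then the image is $\pi_L$, and $r\ge n$ because $F$ has rank $n$.

Otherwise fix $x\in P(H)$. By Lemma \ref{LemGreen}, the only $\nu\in N$ with $\nu x\in P(H)$ is $\nu=1$. In particular $H\cap N=1$, so the image of $H$ is free.

Suppose that $\ell\in\Stab_G(x)$ lies in $HN$, say $\ell=h\nu$. Then $\nu x=h^{-1}x\in P(H)$, so $\nu=1$ and $\ell\in F$. But a power of $\beta$ preserves each boundary circle of $D_n$, so $\Stab_G(x)$ contains an element with no non-zero power in $F$. No non-zero power of this element lies in $HN$. Thus the image of $H$ has infinite index.
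\end{proof}

Theorem \ref{ThmFree} follows from Proposition \ref{PropFree} and Corollary \ref{CorCount}. Theorem \ref{ThmProngs} follows from Proposition \ref{PropFree} and case (A) of Lemma \ref{LemCount}.

\medskip
\noindent{\bf Theorem \ref{ThmMain}.} {\it Let $\beta\in B_n$ and let $k$ be an integer with $3\le k\le n$. If $|\omega(\beta)|>k-2$, then $\mr(\widehat\beta)\ge k$. In particular, if $|\omega(\beta)|>n-2$, then the meridional rank, bridge number and braid index of $\widehat\beta$ all equal $n$.}

\begin{proof}
Put $r=k-1$, so that $2\le r<n$ and $|\omega|>r-1$. By Corollary \ref{CorCount} and Proposition \ref{PropFree}, no $r$ meridians generate $\pi_L$, unless we are in case (A) with $r=q=2$.

In that remaining case we use an essential lamination in the double branched cover $M$ of $L$; compare \cite{BH}. Suspend the stable lamination on $\Sigma$, and lift it to $M$. The result has no compact leaves, and its complementary regions are of three kinds.
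\begin{itemize}
\item A region containing a lift of the axis is a solid torus whose cusps meet a meridian $q=2$ times. It is an ideal bigon bundle over the circle.
\item A region coming from a complementary polygon, or from a hole of weight one, is a bundle whose fiber is an ideal polygon with at least two sides. For a hole, the branching doubles the number of sides.
\item A region coming from a hole of larger weight is a bundle whose fiber is a surface, other than a disk, with crowns attached to its boundary.
\end{itemize}
Each region is irreducible, and its boundary leaves are incompressible and end-incompressible. So the lamination is essential. By Gabai and Oertel \cite{GO}, a closed 3-manifold with an essential lamination has universal cover $\mathbb R^3$. Hence $\pi_1(M)$ is not cyclic. If two meridians generated $\pi_L$, then killing their squares would give a quotient of the infinite dihedral group, and its index two subgroup $\pi_1(M)$ would be cyclic. So $\mr(L)\ge3$.

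The last assertion follows by taking $k=n$, since the braid index of $L$ is at most $n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemFold}]
We define a complexity, and show that it can be lowered whenever the conclusion fails.

\smallskip
\emph{The complexity.} A \emph{gap} of a non-empty set $I\subset\Z$ is a maximal interval of integers that misses $I$ and lies between two elements of $I$. A gap has \emph{cost} $1$ if it is a single integer, and cost $2$ otherwise. Let $\psi(I)$ be the total cost of the gaps. We use two facts.
\begin{enumerate}
\item[(i)] Deleting one element from $I$ increases $\psi$ by at most $1$.
\item[(ii)] Call a family of sets $I_\lambda$ \emph{chained} if any two members are joined by a finite sequence of members in which consecutive ones intersect. For a chained family, $\psi(\bigcup I_\lambda)\le\sum\psi(I_\lambda)$.
\end{enumerate}
Fact (i) is clear. For (ii), write $\psi=\psi_1+\psi_2$, where $\psi_i(I)+1$ is the number of components of the graph on $I$ that joins integers at distance at most $i$. Each $\psi_i$ satisfies the inequality.

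For a subgroup $H\le F$ and an $H$-invariant set $X\subset\Omega$, put
\[\Psi(H,X)=\sum_{w\in H\backslash\cA}\psi(s_w(X)),\qquad \Psi(H)=\Psi(H,P(H)).\]
The complexity $\Psi(H)$ is finite for an $r$-subgroup $H\ne F$. Indeed, let $K\subset\cP$ be the finite set of lines fixed by the generators. For a generator $\mu$, the sets $hK$ and $h\mu K$ intersect. So for each $w$ the sets $s_w(hK)$, $h\in H$, are chained, and their union is $s_w(P(H))$. As $H$ acts freely on $\cA$, fact (ii) gives $\Psi(H)\le\sum_{w\in\cA}\psi(s_w(K))$. This sum is finite by (S3).

Among the $r$-subgroups with the given image, we may assume that none equals $F$. Choose one, $H$, with $\Psi(H)$ least. Suppose that for some $v$ the set $I=s_v(P(H))$ contains integers $d<d'$ that are congruent modulo $q$. Since $|I|\le q$, there is $j\notin I$ with $d<j<d'$. Let $e$ be the cost of the gap containing $j$, and let $I_1$ and $I_2$ be the parts of $I$ below and above $j$.

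\smallskip
\emph{Cutting.} Let $Q$ be sector $j$ at $v$. It contains no line $hv$ with $h\in H\setminus\{1\}$. Otherwise (S2) would make $s_{hv}(P(H))$ a single point, whereas this set is a translate of $I$. By (S2) again, the $H$-translates of $Q$ are pairwise disjoint.

The limit set of $F$ is nowhere dense in the circle, so $Q$ contains a boundary line other than $v$. Join $v$ to that line by an arc $\alpha\subset Q$. This arc projects to a properly embedded arc in $\overline S$, which cuts $\overline S$ into two simply connected surfaces. Let $Z_1$ and $Z_2$ be the components of $\wD\setminus H\alpha$ adjacent to $\alpha$, with $Z_1$ on the side of the sectors numbered below $j$. Put $H_i=\Stab_H(Z_i)$. Then $H=H_1*H_2$, and $H_i$ is generated by $r_i$ meridians with $r_1+r_2\le r$. The frontier of $Z_i$ is $H_i\alpha$, and $P(H_i)$ consists of the lines of $P(H)$ that lie in $Z_i$. Put $X_i=P(H_i)\cup H_iv$. We claim that
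\begin{equation}\label{EqCut}
\Psi(H)\ge\Psi(H_1,X_1)+\Psi(H_2,X_2)+e.
\end{equation}

To see this, we compute $s_w(X_1)$ for each $w\in\cA$. A line $x\in P(H)\setminus P(H_1)$ lies beyond $h\alpha$, as seen from $Z_1$, for some $h\in H_1$. This means that $s_v(h^{-1}x)>j$. Conversely, some such $x$ lies beyond each $h\alpha$. If $w$ lies on the same side of $h\alpha$ as $Z_1$, then $s_v(h^{-1}w)\le j$, and (S2) gives $s_w(x)=s_w(hv)$.

It follows that $s_w(X_1)=s_w(P(H))$ when $w\subset Z_1$. Applying the same observation with $w=v$ and $h\ne1$ gives $s_v(X_1)=I_1$. Any line $w$ that is neither contained in $Z_1$ nor a member of $H_1v$ satisfies $s_v(h^{-1}w)\ge j$ for some $h\in H_1$. For such $w$, (S2) shows that $s_w(X_1)=\{s_w(hv)\}$, which has no gaps.

The corresponding statements hold for $X_2$. The $H_1$-orbits of lines in $Z_1$, the $H_2$-orbits of lines in $Z_2$, and the line $v$ represent distinct $H$-orbits. Since $\psi(I)=\psi(I_1)+\psi(I_2)+e$, inequality \eqref{EqCut} follows.

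\smallskip
\emph{Regluing.} Let $t$ be the power of $t_v$ that shifts the sectors at $v$ by $d-d'$. Put
\[H_2'=tH_2t^{-1},\qquad H'=\langle H_1,H_2'\rangle.\]
Since $t\in N$, the group $H'$ is an $r$-subgroup with the same image as $H$. So $H'\ne F$, and $H'$ acts freely on $\cA$. Put $P'=P(H')$ and
\[X'=H'(X_1\cup tX_2)=P'\cup H'v.\]

Fix $w\in\cA$ and $h\in H'$. The sets $s_w(hX_1)$ and $s_w(htX_2)$ intersect. If $w\ne hv$, both contain $s_w(hv)$. If $w=hv$, this holds because $d\in I_1\cap(I_2+d-d')$. As $H_1$ and $H_2'$ generate $H'$, the sets $s_w(hX_1)$ for $h\in H'/H_1$ and $s_w(htX_2)$ for $h\in H'/H_2'$ together form a chained family. Apply (ii) and sum over $w\in H'\backslash\cA$. With \eqref{EqCut}, this gives
\begin{equation}\label{EqGlue}
\Psi(H',X')\le\Psi(H_1,X_1)+\Psi(H_2,X_2)\le\Psi(H)-e.
\end{equation}

\smallskip
\emph{Removing the orbit of $v$.} It remains to compare $\Psi(H')$ with $\Psi(H',X')$. Call $w\in\cA\setminus\{u\}$ an \emph{anchor} of $u\in\cA$ if
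\[|s_w(P')|\ge2\qquad\text{and}\qquad s_w(u)\notin s_w(P').\]

A line has at most one anchor. Suppose that $w\ne w'$ are both anchors of $u$. Some $x\in P'$ has $s_w(x)\ne s_w(w')$, so $s_{w'}(w)\in s_{w'}(P')$ by (S2). Likewise $s_w(w')\in s_w(P')$. The first fact gives $s_{w'}(u)\ne s_{w'}(w)$. Then $s_w(u)=s_w(w')\in s_w(P')$, a contradiction.

Only lines $w$ with $|s_w(P')|\ge2$ contribute to $\Psi(H')$. For such a line, the elements of $s_w(X')\setminus s_w(P')$ come from lines of $H'v$ that have $w$ as their anchor. If $v$ has no anchor, we get $\Psi(H')\le\Psi(H',X')<\Psi(H)$, contrary to the choice of $H$.

So $v$ has an anchor $w$. The anchor of $hv$ is $hw$, and $H'$ acts freely on $\cA$. Thus, among the orbits that contribute to $\Psi(H')$, only that of $w$ loses an element, and it loses exactly one. By (i),
\begin{equation}\label{EqAnchor}
\Psi(H')\le\Psi(H',X')+1.
\end{equation}

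We claim that $e=2$ in this case. By (S2), $s_v(P')=\{s_v(w)\}$. If $h\in H'\setminus\{1\}$ had $s_v(hv)\ne s_v(w)$, then $s_w(hv)=s_w(v)$. This would make $w$ the anchor of $hv$, so $hw=w$, which is impossible. Hence $s_v(X')$ is a single point. It contains $I_1$ and $I_2+d-d'$, so $I=\{d,d'\}$. As $d'-d\ge q\ge3$, the gap has cost $2$. Now \eqref{EqGlue} and \eqref{EqAnchor} give $\Psi(H')<\Psi(H)$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma \ref{LemGreen}]
The set $R=\{-1,0,\dots,q-2\}$ is a complete set of residues modulo $q$, and it contains $0$ and $\pm1$. For $z\in\Omega$ put
\[B(z)=\{v\in\cA\setminus\{z\}\mid \angle_v(x,z)\notin R\}.\]
This set is finite by (S3). Let
\[W=\{z\in\Omega\mid B(z)=\emptyset\},\qquad N_W=\langle t_v\mid v\in W\cap\cA\rangle.\]
Note that $x\in W$.

\smallskip
\emph{Step 1: every non-trivial element of $N_W$ moves $x$ out of $W$.} Write the element as $t_{v_1}^{a_1}\cdots t_{v_k}^{a_k}$, with $v_i\in W\cap\cA$, $v_i\ne v_{i+1}$ and $a_i\ne0$. Put $z_i=t_{v_i}^{a_i}\cdots t_{v_k}^{a_k}x$. We show by descending induction that $v_i\in B(z_i)$. For $i=k$ this is (S1).

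Suppose that $v_{i+1}\in B(z_{i+1})$. Since $v_i\in W$, we have $s_{v_{i+1}}(z_{i+1})\ne s_{v_{i+1}}(v_i)$. By (S2), $\angle_{v_i}(x,z_{i+1})=\angle_{v_i}(x,v_{i+1})$, and this lies in $R$. Adding $a_iq$ moves it out of $R$, so $v_i\in B(z_i)$.

\smallskip
\emph{Step 2: every $N_W$-orbit in $\Omega$ meets $W$.} Let $z\notin W$. We first find a line $v\in B(z)\cap W$. Suppose that $v\in B(z)$ and $w\in B(v)$. Then $s_w(x)\ne s_w(v)$, so $s_v(w)=s_v(x)\ne s_v(z)$. Hence $s_w(z)=s_w(v)$, and $w\in B(z)$. Thus $B(v)\subset B(z)\setminus\{v\}$. By induction on $|B(z)|$, some $v\in B(z)$ has $B(v)=\emptyset$.

Fix such a $v$, and let $z'=t_v^az$ with $a$ chosen so that $\angle_v(x,z')\in R$. We call the passage from $z$ to $z'$ a \emph{move}, and we show that moves cannot continue forever. Define
\[\varphi(s)=\begin{cases}0&\text{if }|s|\le1,\\ 1&\text{if }2\le s\le q-2,\\ 3&\text{if $s$ is a non-zero multiple of $q$},\\ 2&\text{otherwise},\end{cases}
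\qquad \Phi(y,z)=\sum_{w\in\cA\setminus\{y,z\}}\varphi(\angle_w(y,z)).\]
The sum is finite by (S3), and $\Phi(v,z')=\Phi(v,z)$ by (S1).

By (S2), $\angle_w(x,v)\ne0$ forces $s_v(w)=s_v(x)$, and $\angle_w(v,z)\ne0$ forces $s_v(w)=s_v(z)$. As $s_v(x)\ne s_v(z)$, no $w$ does both. We conclude the following.
\begin{itemize}
\item[($*$)] The list of non-zero angles of the pair $(x,z)$ consists of those of $(x,v)$, those of $(v,z)$, and $\angle_v(x,z)$.
\end{itemize}
In particular, $\Phi(x,z)=\Phi(x,v)+\Phi(v,z)+\varphi(\angle_v(x,z))$.

Suppose first that $\angle_v(x,z')\ne0$. Then ($*$) holds for $z'$ as well. The move replaces the single angle $\angle_v(x,z)$ by a congruent non-zero element of $R$. So $\Phi(x,z')<\Phi(x,z)$.

Suppose instead that $\angle_v(x,z')=0$, so that $\varphi(\angle_v(x,z))=3$. For $w\ne v,z'$ we have
\[\varphi(\angle_w(x,z'))\le\varphi(\angle_w(x,v))+\varphi(\angle_w(v,z')),\]
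unless $x$, $v$ and $z'$ lie in three different sectors at $w$. At most one $w$ is exceptional in this way. Indeed, if $w$ is exceptional and $w'\ne w$, then at least two of the three lines lie outside the sector at $w$ that contains $w'$, and by (S2) these two share a sector at $w'$.

At an exceptional $w$, the left side exceeds the right side by at most $2$. This is because the right side can vanish only if $|\angle_w(x,z')|\le2<q$. Hence
\[\Phi(x,z')\le\Phi(x,v)+\Phi(v,z)+2<\Phi(x,z).\]
So every move lowers $\Phi(x,\cdot)$, and after finitely many moves we reach $W$.

\smallskip
\emph{Step 3: conclusion.} By Step 2, every $t_u$ is conjugate under $N_W$ to a generator of $N_W$. So $N=N_W$. By Step 1, the only point of $Nx$ in $W$ is $x$, and $\nu x\notin W$.

Apply moves to $\nu x$ until it reaches $W$. The process must end at $x$. Suppose that no angle of $(x,\nu x)$ is a non-zero multiple of $q$. Then, by ($*$), every move is of the first kind, and only replaces one non-zero angle by a congruent non-zero angle. The pair $(x,\nu x)$ has a non-zero angle, because $\nu x\notin W$. So the final pair $(x,x)$ has one too, which is absurd.
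\end{proof}

\section{Sharpness and further questions}\label{SecSharp}

\subsection{Extremal braids}
The following is a variant of the examples in \cite{MN}, discussed also in \cite{FH}. Let $\sigma_1,\dots,\sigma_{n-1}$ be the standard generators of $B_n$, and let $\Delta_{n-1}^2$ be the full twist on the first $n-1$ strands. For $j\ge1$ put
\[\beta_{n,j}=\Delta^{2j}\,\Delta_{n-1}^{-2j}\,\sigma_1\cdots\sigma_{n-2}.\]
A braid that does not involve the last strand has $\omega=0$, so $\omega(\beta_{n,j})=j$.

The closure has two components, which lie on nested standard tori about an unknot $C$. The inner component runs $n-1$ times along $C$ and once around it. The outer component runs once along $C$ and $j$ times around it. Taking $C$ as the axis displays the link as a closed braid on $j+1$ strands, so its meridional rank is at most $j+1$. With $j=k-2$, this shows that the inequality $|\omega|>k-2$ in Theorem \ref{ThmMain} cannot be relaxed, for any $3\le k\le n$.

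\subsection{What remains open}
We have not settled the question of Cappell and Shaneson in general. Nor does Theorem \ref{ThmMain} contain Cornwell's bound. For instance, it gives $\mr=n$ for the $(n,m)$ torus knot only when $|m|>n(n-2)$, while KCH representations do so whenever $|m|>n$.

A natural next case is that of positive $n$-braids that contain one full twist. Himeno proved that a knot of this form has bridge number $n$ \cite{Him}. The braids $\beta_{n,j}$ show that, for $n\ge4$, the corresponding statement about meridional rank cannot follow from the size of $\omega$ alone. It would follow from Cornwell's bound if Theorem \ref{ThmKCH} held with $j=1$ for every positive $\gamma$. We do not know whether it does.

\end{document}
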